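# The self-energy of the Pauli–Fierz electron with spin grows like Λ^{4/3}

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the ultraviolet growth exponent of the ground state energy of an electron with Pauli kinetic energy in non-relativistic QED. For every nonzero charge the energy is $\Lambda^{4/3+o(1)}$ as the cutoff $\Lambda$ tends to infinity. The same holds at every fixed total momentum. This closes the gap between the exponents $1$ and $3/2$ left by Lieb and Loss in 1999.

## 1. Introduction

On $L^2(\mathbb R^3;\mathbb C^2)\otimes\mathcal F$, with $\mathcal F$ the photon Fock space, consider

$$H=\tfrac12\big(\sigma\cdot(p+eA_\Lambda(x))\big)^2+H_f,$$

$$A_\Lambda(x)=(2\pi)^{-3/2}\sum_{j=1,2}\int_{|k|\le\Lambda}\frac{\varepsilon_j(k)}{\sqrt{2|k|}}\big(e^{ik\cdot x}a_j(k)+e^{-ik\cdot x}a_j^*(k)\big)\,dk .$$

Here $H_f=d\Gamma(|k|)$, and there is no normal ordering. This is the model of Hasler and Siebert [HS], with their spin vector taken to be $\sigma/2$, that is, with gyromagnetic ratio $g=2$. Let $E(\Lambda)=\inf\operatorname{spec}H$, and let $E(\Lambda,\xi)$ be the bottom of the spectrum of the fiber of total momentum $\xi$. Hasler and Siebert study the infrared behaviour of the fiber $\xi=0$ at arbitrary coupling. We study the ultraviolet behaviour, also at arbitrary coupling.

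**Previous results.** Lieb and Loss [LL] posed the problem of finding the growth of the self-energy at fixed $e$.

- Without spin they gave bounds of orders $\Lambda^{3/2}$ and $\Lambda^{12/7}$. Bach and Hach [BH] showed that $12/7$ is the exponent for product states. Futakuchi [Fu] recently proved that it is the true exponent and found the constant.
- With spin, the best bounds I know of are those announced in [LL, Theorem 1.7]:
$$c\Lambda\le E(\Lambda)\le C\Lambda^{3/2}.$$
The expansions in [CH, BV] concern small $e$ at fixed $\Lambda$.

We show that neither exponent in the spin case is sharp, and we find the correct one.

**Theorem 1.** *Let $e\ne0$ and $\kappa>0$. There are $C$ and $\Lambda_0$ such that, for all $\Lambda\ge\Lambda_0$ and $\xi\in\mathbb R^3$,*

$$\Lambda^{4/3}\exp\big(-(\log\Lambda)^\kappa\big)\ \le\ E(\Lambda)\ \le\ E(\Lambda,\xi)\ \le\ \Lambda^{4/3}(\log\Lambda)^C+|\xi| .$$

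The theorem determines the exponent, but not an asymptotic constant. Its proof does not use the inequality $E(\Lambda,\xi)\ge E(\Lambda,0)$, which [HS] leave open in the presence of spin.

For $0\le g<2$ the exponent is instead $12/7$. Indeed, the Hamiltonian is then a convex combination of $H\ge0$ and the spinless Hamiltonian, and averaging over the spin bounds its energy by the spinless energy. So [Fu] applies.

**Method.** After scaling, the problem is to minimize $\delta^2+M^2/\Lambda$, where $\delta=\|\sigma\cdot(p+A)\Psi\|$ and $M^2$ measures the field energy. We prove an uncertainty principle $\delta M^2\gtrsim1$ and show that it is saturated, both up to factors smaller than any power of $\Lambda$.

For the upper bound, the electron occupies a zero mode (cf. [LY]) of a magnetic trap of size $R$. The vacuum fluctuations inside the trap are squeezed by a logarithmic factor, at a cost $M^2\approx R^3$, and are then removed by a homogenization corrector. The eigenvalue has gradient about $R^{-3/2}$ in field space, so it can be confined to $\delta\approx R^{-3}$ at the same cost. The best choice is $R=\Lambda^{1/9}$.

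For the lower bound, varying $A$ in the direction of its own magnetic field moves small eigenvalues monotonically (cf. [El]). If $\delta M^2\ll1$, a virial estimate forces the resulting positive kernel to be approximately a divided difference. Operator monotone functions on the whole line are affine [Lo], and a quantitative form of this fact expels the electron from regions where the field is typical. Atypical regions are too rare to hold it. This argument was motivated by the rare resonances of disordered Weyl fermions [NHS].

## 2. Reduction to finitely many modes

Let $L$ be a large power of $2$, $\lambda=\log L$, $\mathbb T=(\mathbb R/L\mathbb Z)^3$ and $\omega=|p|$. Constants $c,C$ may depend on $e$ and $\kappa$. We use the following shorthand.

- $\mathsf P$ is any quantity bounded by $\lambda^C$.
- A quantity is *negligible*, written $\mathrm{negl}$, if it is $O(\lambda^{-n})$ for every $n$.
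- $O(L^{-\infty})$ means $O(L^{-n})$ for every $n$. An event is *overwhelming* if its probability is $1-O(L^{-\infty})$.

Let $\mathcal A$ be the space of real vector fields on $\mathbb T$ with Fourier support in $0<|k|\le1$, with the $L^2$ scalar product. Let $\mathcal A^\perp$ be its divergence-free subspace. On either space, $\mu$ is the centered Gaussian measure with covariance $\mathsf C=e^2/(2\omega)$, and $\|a\|_\mu=\|\mathsf C^{-1/2}a\|_2$.

Bernstein's and Sobolev's inequalities give, for $a\in\mathcal A$,

$$\|a\|_q\le C\|a\|_\mu\le C\|a\|_2\quad(3\le q\le\infty),\qquad \sum_{\text{unit cubes }Q}\sup_Q|a|^2\le C\|a\|_2^2. \tag{1}$$

We use Gaussian concentration freely. In particular, the supremum over a unit cube of a centered stationary band-limited Gaussian field of bounded variance has Gaussian tails. For a standard Gaussian coordinate $t$, integration by parts gives

$$\|t\phi\|\le\sqrt2\,\|\phi\|+2\|\partial_t\phi\|. \tag{2}$$

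For a field $A$ write $B=\operatorname{curl}A$, $v=p+A$ and $D=D(A)=\sigma\cdot v$. Then

$$D^2=v^2+\sigma\cdot B. \tag{3}$$

A *state* is a unit vector $\Psi\in L^2(\mu;L^2(\mathbb T;\mathbb C^2))$ for which

$$\delta=\|D\Psi\|,\qquad M^2=1+\|\nabla_A\Psi\|^2$$

are finite. The gradient $\nabla_A$ refers to the $L^2$ scalar product.

**Theorem 2.** *For large $L$ the following hold for states over $\mathcal A^\perp$.*

*(a) Some state has $\delta\le CL^{-1/6}$ and $M^2\le\mathsf PL^{1/6}$.*

*(b) Every state with $M\le L$ has $\delta M^2\ge\exp(-\lambda^\kappa)$.*

*Proof of Theorem 1.* Choose $\Lambda^2\le L<2\Lambda^2$. We claim that

$$\Lambda^{-2}E(\Lambda)+\Lambda^{-1}\asymp\inf_\Psi\,(\delta^2+M^2/\Lambda). \tag{4}$$

By dilation, $\Lambda^{-2}H$ is unitarily equivalent to $\frac12(\sigma\cdot(p+eA_1))^2+\Lambda^{-1}H_f$. We group the modes into cells, as in [LT, Fu]. Let $[k]$ be the point of $\frac{2\pi}L\mathbb Z^3$ nearest to $k$. Replace the coupling function $g_x(k)$ of $A_1(x)$ by $g_x([k])$, taken to be $0$ if $[k]=0$.

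Choose polarization vectors with gradient $O(1/|k_\perp|)$, where $k_\perp=(k_1,k_2)$. For $|x|\le L^{1/2}$,

$$\int(1+|k|^{-1})\,|g_x(k)-g_x([k])|^2\,dk\le C/L .$$

Indeed, the cells within $C/L$ of the $k_3$-axis or of the unit sphere contribute $O(1/L)$. On the others use $|\nabla_kg_x|\le C|k|^{-1/2}(|x|+|k_\perp|^{-1})$. So the replacement changes $A_1(x)\Psi$ by at most $CL^{-1/2}\|(H_f+1)^{1/2}\Psi\|$.

The new field involves only the normalized indicator functions of the cells with $0<|[k]|\le1$. On these cells $\frac12|[k]|\le|k|\le2|[k]|$. Hence $H_f$ dominates half the discrete field energy, and its expectation is at most twice that energy when the other modes are empty. In the Schrödinger representation of the discrete modes, the field times $e$ is $A\in\mathcal A^\perp$, the vacuum measure is $\mu$, and the field energy is $\frac{e^2}2\|\nabla_A\Psi\|^2$.

In both models, IMS localization and translation invariance confine the electron to $|x|\le L^{1/2}$ at a cost $C/L$. This proves (4).

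Since $\delta^2+M^2/\Lambda\ge(\delta M^2/\Lambda)^{2/3}$, Theorem 2, used with a smaller $\kappa$, gives both bounds on $E(\Lambda)$.

Photons with $|k|>\Lambda$ are free, and the fiber energies are continuous in $\xi$. Therefore $E(\Lambda,\xi)\le E(\Lambda,\xi-k)+|k|$ for $|k|>\Lambda$. Using two such photons gives $E(\Lambda,\xi)\le E(\Lambda,\xi')+|\xi-\xi'|+4\Lambda$ for all $\xi'$. The total momentum is bounded by $|p|+H_f$, so as quadratic forms

$$E(\Lambda,\xi)\le H+|p|+H_f+|\xi|+4\Lambda .$$

Finally, $\|A_\Lambda\Psi\|^2\le C\Lambda\langle H_f+\Lambda\rangle$ implies $\|p\Psi\|\le C\langle H+\Lambda\rangle$ for unit vectors $\Psi$. Hence $E(\Lambda,\xi)\le C(E(\Lambda)+\Lambda)+|\xi|$. ∎

## 3. The upper bound

### 3.1 A magnetic trap

Use cylindrical coordinates $(r,\theta,z)$ on $\mathbb R^3$. Let $T_\varrho$ be the solid torus of radius $\varrho$ around the circle $\{r=4,z=0\}$. Fix two smooth, compactly supported, axisymmetric functions: $\beta$, equal to $1$ near $T_3$ and to $0$ near the axis, and $0\le\alpha\le1$, supported in $T_1$ and equal to $1$ on $T_{1/2}$.

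Put $F=\operatorname{curl}(-\frac13\beta r^2e_\theta)$. This field has no $\theta$-component. On $T_3$ we have $F=-re_z$ and $\operatorname{curl}F=e_\theta$.

The operator $J=-i\partial_\theta+\sigma_3/2$ has spectrum $\mathbb Z+\frac12$ and commutes with $\sigma_\theta=\sigma\cdot e_\theta$. Put $S=\operatorname{sgn}(J)\sigma_\theta$. For large $b$, $0\le t\le1$ and a bounded smooth real field $a$, define on $H^1(\mathbb R^3;\mathbb C^2)$

$$\mathcal D_t^a=\sigma\cdot(p+bF+t\alpha e_\theta+a)+1_{T_3^c}S .$$

The last term is auxiliary. It opens a gap outside the trap and vanishes on the support of the final trial state.

**Lemma 3.** *Suppose that a smooth matrix function $U$ with bounded gradient satisfies $\|U-1\|_\infty\le b^{-2}$ and $\|\sigma\cdot(p+a)U\|_\infty\le b^{-2}$. Let $I=[-\frac1{32},\frac1{32}]$. Then the spectral projection of $\mathcal D_t^a$ for $I$ has rank at most $Cb^3$. Normalized eigenfunctions with eigenvalue in $I$ satisfy*

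$$\|\psi\|_4\le Cb,\qquad \|1_{T_2^c}\psi\|\le C\exp(-cb^{1/4}).$$

*Moreover, $0$ is an eigenvalue for some $t\in[0,1]$.*

*Proof.* Let $\psi_\pm$ be the components with $\sigma_\theta=\pm1$. First take $a=0$. The substitution $u=r^{1/2}e^{i\theta\sigma_3/2}\psi$ turns $\sigma\cdot p$ into $\sigma_1p_r+\sigma_2J/r+\sigma_3p_z$ and $\sigma_\theta$ into $\sigma_2$. The terms with $\sigma_1$ and $\sigma_3$ anticommute with $S$, so

$$\operatorname{Re}\langle S\psi,\mathcal D_0^0\psi\rangle=\langle\psi,(|J|/r+1_{T_3^c})\psi\rangle\ge\tfrac1{14}\|\psi\|^2 .$$

This holds for test functions supported off the axis, and the inequality extends to $H^1$ by density.

If $\psi$ is supported in $T_3$, the bound $p_r^2+(p_z-br)^2\ge b$ gives $\|(p+bF)\psi\|^2\ge(b-\frac14)\|\psi\|^2$. By (3), $2b\|\psi_+\|^2\le\|\mathcal D_0^0\psi\|^2+\frac14\|\psi\|^2$.

For general $a$ write $\psi=U\phi$. The hypotheses give

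$$\|\mathcal D_t^aU\phi-\mathcal D_t^0\phi\|\le Cb^{-2}(\|p\phi\|+b\|\phi\|)\le Cb^{-1}(\|\mathcal D_t^0\phi\|+\|\phi\|). \tag{5}$$

Consequently $\|\phi\|_{H^1}\le Cb(\|\mathcal D_t^a\psi\|+\|\psi\|)$, and

$$\operatorname{Re}\langle S\psi,\mathcal D_0^a\psi\rangle\ge\tfrac1{15}\|\psi\|^2-Cb^{-1}\|\mathcal D_0^a\psi\|^2, \tag{6}$$

$$b\|\psi_+\|^2\le C(\|\mathcal D_t^a\psi\|^2+\|\psi\|^2)\qquad\text{if }\operatorname{supp}\psi\subset T_3. \tag{7}$$

*Rank and $L^4$ bound.* By (6), $\|\mathcal D_0^a\psi\|\ge\|\psi\|/16$. Thus every $\psi$ in the spectral subspace of $\mathcal D_t^a$ for $I$ satisfies

$$\|\alpha\psi\|\ge\|\psi\|/32. \tag{8}$$

Hence $\|\phi\|_{H^1}\le Cb\|1_{T_1}\phi\|$. This gives the $L^4$ bound. By Poincaré's inequality, $\phi$ is determined by its averages over $Cb^3$ cubes of side $c/b$ covering $T_1$. This bounds the rank.

*Decay.* Let $\mathcal D_t^a\psi=E\psi$ with $E\in I$ and $\|\psi\|=1$. Put $m(\varrho)=\|1_{T_\varrho^c}\psi\|^2$ and $\Delta=Kb^{-1/4}$. For $1\le\varrho\le2$ take axisymmetric cutoffs $h,\tilde h$ with gradients $O(1/\Delta)$ such that:

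- $h=0$ on $T_{\varrho+\Delta}$ and $h=1$ outside $T_{\varrho+2\Delta}$;
- $\tilde h=1$ on $\operatorname{supp}\nabla h$, and $\tilde h$ is supported in $T_{\varrho+3\Delta}\setminus T_\varrho$.

By (7), $\|\tilde h\psi_+\|^2\le Cb^{-1}\Delta^{-2}m(\varrho)$. We have $\mathcal D_0^ah\psi=Eh\psi-i(\sigma\cdot\nabla h)\psi$, and $\sigma\cdot\nabla h$ exchanges the components $\pm$. So (6) yields

$$c\|h\psi\|^2\le\Delta^{-1}\|\tilde h\psi_+\|\,\|\tilde h\psi\|+b^{-1}\Delta^{-2}m(\varrho)\le CK^{-2}m(\varrho).$$

For a large constant $K$ we get $m(\varrho+3\Delta)\le m(\varrho)/2$. Iteration gives the decay.

*Crossing.* By (7), applied to a cutoff of $\psi$, and by (8), each analytic eigenvalue branch in the interior of $I$ satisfies

$$dE/dt=\langle\psi,\alpha\sigma_\theta\psi\rangle\le-2^{-10}+C/b .$$

Put $r'=r-4$ and let $\sigma_2u_0=-u_0$. The function

$$u=e^{-i\theta/2}\exp\big(-b(r'^2+z^2)/4+ibz(4+r'/2)\big)u_0$$

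is annihilated by $\sigma_1p_r+\sigma_3(p_z-br)$, and $\sigma_2(J/r+t\alpha)u=(\frac1{2r}-t\alpha)u$. Cut it off to $T_{1/2}$ and use (5). This shows that $\mathcal D_{1/8}^a$ has an eigenvalue of size $O(b^{-1/2})$. Its branch crosses zero at some $t=\frac18+O(b^{-1/2})$. ∎

### 3.2 The corrector

Let $\gamma=1/L$. For $a\in\mathcal A^\perp$ let $U[a]=i\gamma(D(a)+i\gamma)^{-1}\mathbf 1$, where $\mathbf 1$ is the constant identity matrix on $\mathbb T$. Thus $D(a)U=i\gamma(1-U)$. Put $N(a)=\|U[a]-1\|_\infty$. We control $U$ by a sensitivity estimate and concentration, in the spirit of [GO].

**Lemma 4.** *There is $\nu>0$ such that $\min(N,\nu)$ is $C\lambda$-Lipschitz for $\|\cdot\|_\mu$. If $Z$ has law $\mu$ and $0\le\eta\le\lambda^{-20}$, the event $N(\eta Z)\le\lambda^{-17}$ is overwhelming.*

*Proof.* Let $G=(\sigma\cdot p+i\gamma)^{-1}$ and $K=\sum_j\sigma_j(U-1)p_jG$. As operators, $(D(a)+i\gamma)U=(1+K)G^{-1}$.

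By Mikhlin's theorem and transference, $p_jG$ is bounded on $L^q(\mathbb T)$, uniformly in $L$ and $3\le q\le4$. Choose $\nu\le\frac12$ so that $\|K\|_{q\to q}\le\frac12$ whenever $N\le\nu$. Then $(D(a)+i\gamma)^{-1}=UG(1+K)^{-1}$.

The kernel of $G$ is $O(|x|^{-2})$. Hence $\|G\|_{q\to\infty}\le C\lambda$ for $q=3+1/\lambda$. By (1),

$$\|\partial_{\dot a}U\|_\infty=\|(D(a)+i\gamma)^{-1}\sigma\cdot\dot a\,U\|_\infty\le C\lambda\|\dot a\|_\mu\qquad\text{if }N(a)\le\nu. \tag{9}$$

This proves the first assertion.

The function $m(\eta)=\mathbb E\min(N(\eta Z),\nu)$ is continuous, and $m(0)=0$. Suppose that $m(\eta)\le\nu/4$. By concentration, $N(\eta Z)\le\nu/2$ is overwhelming.

Multiply $U(x)-1$ by a Lipschitz function of $N$ that equals $1$ for $N\le\nu/2$ and $0$ for $N\ge\nu$. By (9) the product is $C\lambda^{-19}$-Lipschitz in $Z$. It is therefore overwhelmingly within $\lambda^{-18}$ of its mean. Elliptic regularity bounds $\|U\|_{C^1}$ by a polynomial in $L$ and $\|Z\|_\infty$. So we may discard the exceptional event in expectations and take a union bound over a polynomially fine net of points $x$. We conclude that overwhelmingly

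$$\|U-\bar U\|_\infty\le C\lambda^{-18},$$

where $\bar U=\mathbb EU(x)$ is independent of $x$ and $|\bar U-1|\le\frac12$.

The operator $\mathcal R=i\gamma(D+i\gamma)^{-1}$ satisfies $\mathcal R^*\mathcal R=\frac12(\mathcal R+\mathcal R^*)$. Spatial reflection conjugates $\mathcal R$ for the field $a$ to $\mathcal R^*$ for the field $-a(-\cdot)$, which has the same law. Compressing to constant functions gives $\bar U=\bar U^*=\mathbb EU^*U$. Thus

$$\bar U(1-\bar U)=\mathbb E(U-\bar U)^*(U-\bar U)=O(\lambda^{-36}).$$

So $N\le C\lambda^{-18}$ overwhelmingly, and $m(\eta)\le\nu/8$. By continuity, the supposition $m(\eta)\le\nu/4$ holds for all $\eta\le\lambda^{-20}$. ∎

### 3.3 Proof of Theorem 2(a)

Set $R=L^{1/18}$, $b=\lambda^8$, $\eta=\lambda^{-20}$ and $\delta_0=R^{-3}$. The field $A_t(x)=R^{-1}(bF+t\alpha e_\theta)(x/R)$ is divergence free and has mean zero. Its projection $\bar A_t$ onto $\mathcal A^\perp$ satisfies $\|A_t-\bar A_t\|_\infty=O(L^{-\infty})$ and $\|\bar A_t\|_\mu\le Cb$.

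**Squeezing.** Let $\mathcal N\subset\mathcal A^\perp$ consist of the fields whose derivatives of order less than $n=\lceil100R\rceil$ vanish at $0$. By Taylor's formula and Bernstein's inequality,

$$\sup_{|x|\le7R}|a(x)|\le\frac{(7R)^n}{n!}\|a\|_\infty\le C\exp(-R)\|a\|_\mu\qquad(a\in\mathcal N). \tag{10}$$

The orthogonal complement $\mathcal K$ of $\mathcal N$ for $\|\cdot\|_\mu$ has dimension at most $CR^3$. Change variables by

$$A=\bar A_t+\eta Z_{\mathcal K}+Z_{\mathcal N},$$

and let $\Phi(A)^2\mu(dA)$ be the law of $A$ when $Z$ has law $\mu$. The Gaussian density gives

$$|\nabla_A\log\Phi|\le C(b+\eta^{-1}\|Z_{\mathcal K}\|_\mu). \tag{11}$$

Let $0\le\vartheta(Z)\le1$ be a cutoff supported where

$$N(\eta Z)\le b^{-2},\qquad\|Z_{\mathcal K}\|_\mu\le\lambda R^{3/2},\qquad\|Z\|_\mu\le L^2,$$

and equal to $1$ where these inequalities hold with half the right sides. By Lemma 4 we can take $\vartheta$ to be $\mathsf P$-Lipschitz, and $\vartheta=1$ overwhelmingly.

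**The state.** Extend $a=\eta Z$ periodically and consider on $\mathbb R^3$

$$\tilde D=\sigma\cdot(p+A_t+a)+R^{-1}1_{RT_3^c}S .$$

On $\operatorname{supp}\vartheta$, Lemma 3 applies to the dilate of $R\tilde D$, with corrector $U[a](R\,\cdot)$. Hence $\tilde D$ has at most $\mathsf P$ eigenvalues $E_i$ in $I/R$. Its eigenfunctions $\psi_i$ satisfy $\|\psi_i\|_4^4\le\mathsf PR^{-3}$ and have norm $O(L^{-\infty})$ outside $RT_2$.

Put $f(E)=(1-E^2/\delta_0^2)_+^m$ with $m=\lceil\lambda^2\rceil$. Let $h$ be a smooth cutoff on the scale $R$, equal to $1$ on $RT_2$ and supported in $RT_3$. Define

$$\Psi(A)=\Phi(A)\,\vartheta(Z)\,h\,f(\tilde D).$$

This function takes values in the Hilbert–Schmidt operators from $L^2(\mathbb R^3;\mathbb C^2)$ to $L^2(\mathbb T;\mathbb C^2)$.

For each $Z\in\operatorname{supp}\vartheta$ there is a $t$ at which $\tilde D$ has a zero mode. Also $\|\partial_t\tilde D\|\le1/R$, and $f\ge c$ on $|E|\le\delta_0/\lambda$. Thus $\int_0^1\|\Psi\|^2dt\ge c\delta_0R/\lambda$, and we fix $t$ with $\|\Psi\|^2\ge1/L$.

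By (10), $A=A_t+a+O(L^{-\infty})$ on $\operatorname{supp}h$. Together with the decay of the $\psi_i$, this gives $\|D\Psi\|\le2\delta_0\|\Psi\|$.

**The gradient.** Let $\dot A$ run through an orthonormal basis of $\mathcal A^\perp$. The corresponding variation $\dot a=\dot A-(1-\eta)\dot A_{\mathcal N}$ is bounded, and it equals $\dot A+O(L^{-\infty})$ on $\operatorname{supp}h$. Let $f[E,E']$ denote the divided difference. The formula for the derivative of $f(\tilde D)$ gives

$$\|\partial_{\dot A}f(\tilde D)\|_{HS}^2\le\sum_{i,j}f[E_i,E_j]^2\,|\langle\psi_i,\sigma\cdot\dot a\,\psi_j\rangle|^2+CR^2\sum_if(E_i)^2\|\dot a\,\psi_i\|^2 .$$

The last term accounts for the spectrum outside $I/R$.

Now sum over $\dot A$. We have $\sum_{\dot A}|\dot A(x)|^2\le C$, and Bessel's inequality gives

$$\sum_{\dot A}|\langle h\psi_i,\sigma\cdot\dot A\,h\psi_j\rangle|^2\le C\|\psi_i\|_4^2\|\psi_j\|_4^2\le\mathsf PR^{-3}.$$

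Since $s^{m-1}\le2s^m+2^{1-m}$ on $[0,1]$, we also have $|f[E,E']|\le\mathsf P\delta_0^{-1}(f(E)+f(E'))+O(L^{-\infty})$. Together with (11), this yields

$$\|\nabla_A\Psi\|^2\le\mathsf P\big(R^3+\delta_0^{-2}R^{-3}+R^2\big)\|\Psi\|^2\le\mathsf PR^3\|\Psi\|^2 .$$

Squared Hilbert–Schmidt norms are sums over columns. So some normalized column of $\Psi$ satisfies both bounds, with constants enlarged by a fixed factor. Since $R^3=L^{1/6}$, this proves (a). ∎

## 4. Tools for the lower bound

The notation of Section 3 is no longer in use.

Extend a state from $\mathcal A^\perp$ to $\mathcal A$ by $\Psi(A+\nabla\phi)=e^{-i\phi}\Psi(A)$, where $\phi$ has mean zero. This leaves $\delta$ unchanged and increases $M^2$ by $L^{-3}\sum_{0<|k|\le1}|k|^{-2}\le C$. Smooth compactly supported states are dense in the form domain, and $\kappa$ is arbitrary. So for Theorem 2(b) it suffices to derive a contradiction from the following.

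**Standing assumption.** $0<\kappa<1$, $L$ is large, and $\Psi$ is a smooth compactly supported state over $\mathcal A$ with

$$M\le2L,\qquad\delta M^2\le\epsilon_0:=\exp(-\lambda^\kappa).$$

Whenever $A$ is realized with law $\mu$ on a probability space, we write $\langle F\rangle=\mathbb E\langle\Psi(A),F\Psi(A)\rangle$ for a random operator or function $F$. Put

$$\mathcal V=\mathbb E\min\{\|v\Psi(A)\|^2,\|\Psi(A)\|^2\}.$$

We shall prove both $\mathcal V\ge\lambda^{-9}$ and $\mathcal V\le C\lambda^{-15}$.

**Lemma 5.** *Let $Q$ be a cube of side $r\ge2$ on which $|\nabla B|\le2r$. Suppose that $|B(x_0)|\ge1$ at a point $x_0\in Q$ at distance at least $1$ from $\partial Q$. Then $\int_Q|\psi|^2\le Cr^8\int_Q|v\psi|^2$.*

*Proof.* After a rotation, $B_3\ge\frac12$ on the ball of radius $1/(4r)$ about $x_0$. Let $\varphi$ be a cutoff to this ball. Since $[v_1,v_2]=-iB_3$, integration by parts gives

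$$\|\varphi\psi\|^2\le C\|\varphi v\psi\|^2+Cr\|\varphi\psi\|\|1_Qv\psi\|.$$

Thus $\|\varphi\psi\|\le Cr\|1_Qv\psi\|$. Apply Poincaré's inequality on $Q$ to $|\psi|$, using $|\nabla|\psi||\le|v\psi|$. The ratio of the two volumes is $Cr^6$. ∎

The hypothesis on $x_0$ is typical. Suppose that a centered stationary Gaussian field has covariance $\mathsf C$ on $\frac14\le|k|\le\frac34$. The spectral density of $B_1$ is then bounded below on a cube of side $2\pi/64$. So its covariance matrix on $64\mathbb Z^3$ is at least $c$, and so are all conditional variances. For distinct points $x_1,\dots,x_n$ of this lattice it follows that

$$\mathbb P(|B(x_i)|<7\text{ for all }i)\le\exp(-cn). \tag{12}$$

**Lemma 6.** *Let $\gamma$ be standard Gaussian measure on $\mathbb R^n$, let $0<\omega_i\le1$, and let $\mathcal T$ be closed with $\gamma(\mathcal T)\ge\frac12$. Put $d(q)^2=\min_{q'\in\mathcal T}\sum_i\omega_i(q_i-q_i')^2$. Then every normalized Hilbert-valued $\phi$ satisfies*

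$$\int d^2\|\phi\|^2d\gamma\le C\Big(1+\sum_i\omega_i\|\partial_i\phi\|^2\Big).$$

*Proof.* Let $q$ have law $\|\phi\|^2\gamma$. Transport the conditional law of $q_i$ given $q_1,\dots,q_{i-1}$ monotonically to the standard Gaussian. This produces $q'$ with law $\gamma$. Talagrand's inequality $W_2^2\le2\,\mathrm{Ent}$ [Ta], the logarithmic Sobolev inequality [Gr], and convexity of the Fisher information give $\mathbb E(q_i-q_i')^2\le4\|\partial_i\phi\|^2$. Finally, $\mathbb E\,d(q')^2\le C$ by concentration. ∎

In terms of fields, let $\mathcal T\subset\mathcal A$ be closed with $\mu(\mathcal T)\ge\frac12$. A measurable choice of nearest point gives

$$A=A_0+a,\qquad A_0\in\mathcal T,\qquad\langle\|\omega a\|_2^2\rangle\le CM^2. \tag{13}$$

The next two lemmas are virial estimates. The first treats fields of moderate $L^2$ norm.

**Lemma 7.** *Let $X:\mathcal A\to\mathcal A$ be measurable with $\langle\|X\|_2^2\rangle\le\mathsf PM^2$.*

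*(a) If $\|X\|_\infty\le\mathsf P$, then $\langle\sigma\cdot X\rangle$ is negligible.*

*(b) If $Y=B-X$ satisfies $\|Y\|_\infty\le\mathsf P$, then $\mathcal V\le|\langle\sigma\cdot Y\rangle|+\mathrm{negl}$.*

*Proof.* Put $M_1=\epsilon_0^{-1/4}M$ and $\tau=M_1^{-2}$. Let $(A,A')$ be the values at times $0$ and $\tau$ of the stationary Ornstein–Uhlenbeck process with Dirichlet form $\|\nabla_A\cdot\|^2$. The pair is exchangeable. Given $A'$, the field $A$ is Gaussian with mean $\exp(-\tau\mathsf C^{-1})A'$ and covariance between $c\tau$ and $2\tau$. Moreover,

$$\mathbb E\|\Psi(A)-\Psi(A')\|^2\le2\tau M^2=2\epsilon_0^{1/2}.$$

Hence $\langle F(A')\rangle=\langle F(A)\rangle+\mathrm{negl}$ whenever $\|F\|\le\mathsf P$. Let $\iota$ be the indicator of $\|X(A')\|_2\le M_1$. By Markov's inequality, $\langle1-\iota\rangle$ is negligible.

Condition on $A'$ and differentiate in the fixed direction $X'=\iota X(A')$:

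$$\langle\Psi,\sigma\cdot X'\Psi\rangle=\partial_{X'}\langle\Psi,D\Psi\rangle-2\operatorname{Re}\langle\partial_{X'}\Psi,D\Psi\rangle .$$

Gaussian integration by parts replaces the first derivative on the right by multiplication with a centered Gaussian variable of standard deviation at most $CM_1^2$. Using (2), we obtain

$$|\langle\sigma\cdot X'\rangle|\le C\delta M_1^2\le C\epsilon_0^{1/2}.$$

This proves (a).

For (b), (3) gives $\mathcal V\le\langle1-\iota\rangle+\delta^2-\langle\iota\,\sigma\cdot B\rangle$. Write $B=(B-B')+X(A')+Y(A')$. Given $A$, the variable $(B-B')(x)$ has variance $O(\tau)$. Its mean is a linear functional of $A$ with Fourier multiplier $O(\tau\omega^2)$. So (2) gives $\langle|B-B'|\rangle\le C(\sqrt\tau+\tau M)$, which is negligible. ∎

The second estimate allows variations throughout the torus. Its error does not grow with the number of blocks.

**Lemma 8.** *Suppose that $A=A^{\rm cl}+\sum_yG_yq_y$, where $G_y:\mathbb R^n\to\mathcal A$ are linear, and let $\theta_y\in\{0,1\}$. Assume that the $q_y$ are independent with standard Gaussian law $\gamma$, and independent of the data $(A^{\rm cl},G_y,\theta_y)$.*

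*Let $\xi\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ and $d=\operatorname{div}\xi-q\cdot\xi$, and let $h$ be real with $\int h\,d\gamma=1$. Assume that*

$$n,\quad\|\xi\|_\infty,\quad\|d\|_\infty,\quad\|h\|_\infty,\quad\Big\|\sum_{y,i}|G_ye_i|\Big\|_\infty,\quad\max_{y,i}\|G_ye_i\|_1$$

*are at most $k=\exp(C\lambda^{\kappa/2})$. Write $\psi^y_q$ for $\Psi(A)$ with $q_y$ set equal to $q$. Then*

$$\sum_y\mathbb E\,\theta_y\Big[\int\langle\psi^y_q,\sigma\cdot G_y\xi(q)\,\psi^y_q\rangle\,\gamma(dq)+\iint d(q)h(q')\operatorname{Re}\langle\psi^y_q,\sigma\cdot G_y(q-q')\,\psi^y_{q'}\rangle\,\gamma(dq)\gamma(dq')\Big]$$

*is negligible.*

*Proof.* On $L^2(\gamma)$ define

$$K=\xi\cdot\nabla+\tfrac12d+\tfrac12\big(|h\rangle\langle d|-|d\rangle\langle h|\big).$$

This is the generator of a unitary flow plus a skew-adjoint operator of rank at most two, so it is skew-adjoint. Its group preserves the domain of $|q|$.

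Since $\int d\,d\gamma=0$, we have $K1=0$. Poincaré's inequality therefore gives $\|K\phi\|\le k^C\|\nabla\phi\|$. With the number operator $\mathsf N=\nabla^*\nabla$, this says $K^*K\le k^{2C}\mathsf N\le k^{2C}\mathsf N^2$. Operator monotonicity of the square root yields $|K|\le k^C\mathsf N$.

Let $K_y$ act on $q_y$, and put $\mathbf K=\sum_y\theta_yK_y$. The summands commute. By Schur's test, $(q_y)\mapsto\sum G_yq_y$ has norm at most $k$. Hence

$$\langle|\mathbf K|\rangle\le\sum_y\langle|K_y|\rangle\le k^CM^2,$$

where the expectations are taken in the vector $\Psi(A)\in L^2(\mathbb P;L^2(\mathbb T;\mathbb C^2))$.

The commutator $W=[\mathbf K,D]=\sum_{y,i}\theta_y\,\sigma\cdot G_ye_i\,[K_y,q_{y,i}]$ is bounded by $k^C$, and $\langle W\rangle$ is the expression in the statement. Take expectations in

$$e^{t\mathbf K}D-De^{t\mathbf K}=\int_0^te^{s\mathbf K}We^{(t-s)\mathbf K}\,ds .$$

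The left side gives at most $2\delta$ in modulus. Since $\|e^{s\mathbf K}\Psi-\Psi\|^2\le2|s|\langle|\mathbf K|\rangle$, we find

$$|\langle W\rangle|\le2\delta/t+k^C(tM^2)^{1/2}.$$

Choose $t=\epsilon_0^{1/2}M^{-2}$. ∎

**Proposition 9.** $\mathcal V\ge\lambda^{-9}$.

*Proof.* Tile $\mathbb T$ by cubes of side between $\lambda$ and $2\lambda$. Let $\mathcal T$ be the set of fields such that $\|\nabla B\|_\infty\le\lambda$ and each cube contains a point with $|B|\ge7$ at distance at least $1$ from its boundary. By (12), $\mu(\mathcal T)\ge\frac12$.

Decompose $A$ as in (13). Let $S$ be the union of the cubes on which $|\operatorname{curl}a|+|\nabla\operatorname{curl}a|$ exceeds $1$ somewhere. By (1), $\langle|S|\rangle\le\mathsf PM^2$. By Lemma 5, $\langle1_{S^c}\rangle\le C\lambda^8\mathcal V$.

For $\psi=\Psi(A)$, the spin density $j=\psi^*\sigma\psi$ satisfies $|j|=|\psi|^2$ and $|\nabla j|\le C|\psi||v\psi|$. Fix a real even Schwartz function $\varphi$ with integral $1$ and Fourier support in the unit ball. Then

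$$\|j-\varphi*j\|_1\le C\|\psi\|\min(\|\psi\|,\|v\psi\|).$$

Let $X$ be $\varphi*(1_Sj/|j|)$ minus its spatial mean, with $j/|j|=0$ where $j=0$. Lemma 7(a) applies to $X$, so

$$\mathrm{negl}=\langle\sigma\cdot X\rangle\ge1-C\lambda^8\mathcal V-C\mathcal V^{1/2}-L^{-3}\langle|S|\rangle .$$

As $M\le2L$, this is impossible if $\mathcal V<\lambda^{-9}$. ∎

## 5. The electron avoids regions where the field is typical

Choose powers of two $\rho\asymp\lambda^{\kappa/5000}$ and $\ell\asymp\lambda^4$, and put $R=\rho^{300}$. Then $R^7\le\lambda^{\kappa/2}$. Write $Q(y,r)=y+[-r,r]^3$.

Fix a Gevrey function $0\le\zeta\le1$ of order $2$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\zeta_s=\zeta(\omega/s)\zeta((1-\omega)/s)$. If $1/s\le\mathsf P$, the kernel of $\zeta_s$ is bounded by

$$\mathsf P\exp\big(-c(s|x|)^{1/2}\big). \tag{14}$$

The same bound holds after composition with fixed powers of $\omega$ and with derivatives. Define the pointwise seminorm

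$$[A]=|B|+|\nabla B|+|\omega A|+R^{1/2}|B-\zeta_{2/R}B| .$$

Under $\mu$, each of these four fields has bounded variance.

Tile $\mathbb T$ by cubes of side $\rho$. For $m=1,\dots,6$, call $A$ *$m$-good* on a tile if $[A]\le\rho+m$ on it and $|B|\ge7-m$ at some point of it at distance at least $1$ from its boundary. Call $A$ $m$-good on a set if it is $m$-good on every tile meeting that set. A perturbation with $[\cdot]\le1$ raises $m$ by at most $1$.

Let $\mathcal N$ be the union of the $6$-good tiles. By Lemma 5,

$$\langle1_{\mathcal N}\rangle\le C\rho^8\mathcal V. \tag{15}$$

Let $\mathcal G$ be the set of $x$ such that $A$ is $4$-good on $Q(x,2\ell)$.

**Proposition 10.** $\langle1_{\mathcal G}\rangle\le C\rho^{-4}\mathcal V+\mathrm{negl}$.

*Proof.* **Step 1: Gaussian coordinates in the direction of $-B$.**

There is a function $\chi\asymp\exp(-|x|^{1/2})$ with Fourier support in the unit ball and $|\nabla\chi|\le C\chi$. To obtain one, convolve $\exp(-(1+|x|^2)^{1/4})$ with the square of the Fourier transform of an even Gevrey bump of order $4/3$ supported in $|k|\le\frac12$. Let $\chi_y$ be the periodization of $\chi((\cdot-y)/R)$. It is $O(L^{-\infty})$ outside $Q(y,\ell/2)$. The index $y$ runs over a translate of $4\ell\mathbb Z^3$ in $\mathbb T$.

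Let $Z$ be an independent copy of $A$. Put $\beta=R^{-1/2}$ and $A'=A+\beta Z$. Define

$$b_y=-\chi_y\,\zeta_{2/R}B'$$

if $|\zeta_{2/R}B'|$ is at most $3\rho$ on $Q(y,\ell)$ and at most $L^6$ on $\mathbb T$. Otherwise put $b_y=0$. Then $b_y\in\mathcal A$, and

$$\sum_y|b_y|\le C\rho,\qquad\|b_y\|_1\le C\rho R^3,\qquad[b_y]\le C\rho R^{1/2}.$$

By (14), both $b_{y'}$ and $[b_{y'}]$ are $O(L^{-\infty})$ on $Q(y,2\ell)$ for $y'\ne y$.

Given $A'$, the field $A$ is Gaussian with mean $A'/(1+\beta^2)$ and covariance $\beta^2\mathsf C/(1+\beta^2)\ge c/R$. Put $\varepsilon=R^{-4}$. By Schur's test this covariance dominates $\varepsilon^2\sum_yb_y\otimes b_y$. We can therefore realize

$$A=A^{\rm cl}+\varepsilon\sum_yt_yb_y,$$

where the $t_y$ are independent standard Gaussians, independent of $(A',A^{\rm cl})$.

Let $\theta_y$ be the indicator of the event that, on $Q(y,\ell)$,

$$A^{\rm cl}\text{ is 5-good}\qquad\text{and}\qquad|b_y+\chi_yB^{\rm cl}|\le3\rho R^{-1/2}\chi_y. \tag{16}$$

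We need two comparisons between $\theta_y$ and the goodness of $A$.

(i) *If $A$ is $4$-good on $Q(y,\ell)$ and $\|A\|_2\le L^5$, then $\mathbb P(\theta_y=1,|t_y|\le3\mid A)\ge\frac12$.*

Indeed, with probability $1-o(1)$ we have $[Z]\le\rho$ on $Q(y,\ell)$ and $\|Z\|_2\le L^5$. Given $(A,Z)$, each $t_{y'}$ is Gaussian with variance at most $1$ and mean $\varepsilon\langle b_{y'},\mathsf C^{-1}(A-Z/\beta)\rangle$. This mean is at most $L^6$ in modulus for every $y'$, and at most $C\varepsilon\rho^2R^{7/2}\le1$ for $y'=y$. So with conditional probability at least $0.9$ we have $|t_y|\le3$ and $\max|t_{y'}|\le L^7$. These bounds imply (16).

(ii) *If $\theta_y=1$, $|t_y|\le3$ and $\max|t_{y'}|\le L^7$, then $Q(y,\ell)\subset\mathcal N$.* This holds because $[A-A^{\rm cl}]\le1$ on $Q(y,2\ell)$.

By (2) and Markov's inequality, the events $\|A\|_2>L^5$ and $\max|t_y|>L^7$ have $\langle\cdot\rangle$-probability $O(1/L)$.

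**Step 2: an almost positive kernel.**

We work in the Hilbert space $\bigoplus_yL^2(\mathbb P;L^2(\mathbb T;\mathbb C^2))$. Let $\psi_t$ be the vector whose $y$-component is $\theta_y\Psi(A)$ with $t_y$ set equal to $t$. Let $f_y$ be $\chi_y^{1/2}$ times a smooth cutoff that equals $1$ on $Q(y,\ell/2)$ and is supported in $Q(y,\ell)$. The operators $f=(f_y)$, $\chi=(\chi_y)$, $V=(\sigma\cdot b_y)$ and $D_0=D(A^{\rm cl})$ act componentwise. Put

$$\phi_t=f\psi_t,\qquad\langle\phi,\phi'\rangle_*=\langle(p+A^{\rm cl})\phi,(p+A^{\rm cl})\phi'\rangle .$$

Consider vectors whose $y$-component is supported in $Q(y,\ell)$ and vanishes when $\theta_y=0$. For these, Lemma 5 gives

$$\|\phi\|\le C\rho^4\|\phi\|_* . \tag{17}$$

Let $T=R^{7/2}$ and

$$r(t)=\|f(D_0+\varepsilon tV)\psi_t\|+L^{-10}\|\psi_t\|,\qquad n(t)=\|\phi_t\|_*+R\,r(t).$$

On $Q(y,\ell)$, the terms $t_{y'}b_{y'}\Psi$ with $y'\ne y$ are $O(L^{-\infty})$ in norm, by (2). Comparing Lebesgue measure with the Gaussian, we see that

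$$\int_{-T}^Tr(t)^2dt\le C\exp(T^2/2)(\delta^2+L^{-17})=\mathrm{negl}.$$

Since $|\nabla f_y|\le CR^{-1}f_y+O(L^{-\infty})$, for $|t|\le T$ we have

$$\|(D_0+\varepsilon tV)\phi_t\|\le C\rho^4R^{-1}n(t),\qquad\|D_0\phi_t\|\le C\rho^5R^{-1/2}n(t). \tag{18}$$

Let $\Gamma(t,s)=\operatorname{Re}\langle\psi_t,V\psi_s\rangle$. By (16) and (17), it equals $-\operatorname{Re}\langle\phi_t,\sigma\cdot B^{\rm cl}\phi_s\rangle$ up to $C\rho^9R^{-1/2}n(t)n(s)$. Now (3) and (18) give

$$|\Gamma(t,s)-\operatorname{Re}\langle\phi_t,\phi_s\rangle_*|\le R^{-1/4}n(t)n(s)\qquad(|t|,|s|\le T). \tag{19}$$

**Step 3: $\phi_t$ is almost constant.**

Fix a smooth even $\varphi\ge0$, equal to $1$ on $[-\frac12,\frac12]$, supported in $[-1,1]$, and nonincreasing on $[0,\infty)$. Put

$$w(t)=\frac{\varphi(R^{-1/4}t)^2}{1+t^2},\qquad h(t)=-\frac{w'(t)}{c_0t},$$

where $c_0\asymp1$ makes $h$ a probability density. Direct computation gives

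$$\int(1+t^2)\frac{w'^2+h^2}w\le C,\qquad\int\frac{w_1^2}w\le CR^{-1/4},\quad\text{where }w_1=\frac{((1+t^2)w)'}t. \tag{20}$$

Let $1\le\tau\le\tau_*:=R^{13/4}$. Apply Lemma 8 in dimension one, with $G_yt=\varepsilon tb_y$. For the functions $\xi$ and $h$ of that lemma take $w(t/\tau)$ and $\tau^{-1}h(t/\tau)$, each divided by the Gaussian density. They are supported in $[-T,T]$, and $T^2\le\lambda^{\kappa/2}$, so the hypotheses hold. After division by $\varepsilon\tau$ we obtain

$$\int w(t)\Gamma(\tau t,\tau t)\,dt+\iint w'(t)h(s)(t-s)\Gamma(\tau t,\tau s)\,dt\,ds=\mathrm{negl}. \tag{21}$$

Replace $\Gamma$ by $\operatorname{Re}\langle\phi_\cdot,\phi_\cdot\rangle_*$. By (19) and (20), the error is at most $CR^{-1/4}\int w(t)n(\tau t)^2dt$. Put

$$\bar\phi_\tau=\int h(t)\phi_{\tau t}\,dt,\qquad z_t=\phi_{\tau t}-\bar\phi_\tau .$$

We have $sh(s)=-w'(s)/c_0$, $\int(w+tw')=0$ and $\int(w'/t)z_t\,dt=0$. So after the replacement, the left side of (21) is exactly

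$$\int w\|z_t\|_*^2\,dt+\operatorname{Re}\Big\langle\int w_1z_t\,dt,\bar\phi_\tau\Big\rangle_*+\frac1{c_0}\Big\|\int w'z_t\,dt\Big\|_*^2 .$$

Drop the last term and estimate the middle one by (20). Absorbing the small multiples of the first term gives

$$\int w\|z_t\|_*^2\,dt\le CR^{-1/4}\|\bar\phi_\tau\|_*^2+\mathrm{negl}.$$

Since $w\ge\frac1{10}$ on $[-3,3]$, consecutive dyadic scales satisfy

$$\|\bar\phi_{2\tau}-\bar\phi_\tau\|_*\le CR^{-1/8}(\|\bar\phi_\tau\|_*+\|\bar\phi_{2\tau}\|_*)+\mathrm{negl}.$$

There are only $O(\log R)$ such scales. Let $N$ be $\|\bar\phi_1\|_*$ plus a sufficiently large negligible number. For every dyadic $\tau\in[1,\tau_*]$ we conclude that

$$\frac1\tau\int_{-3\tau}^{3\tau}\|\phi_t-\bar\phi_1\|_*^2\,dt\le R^{-1/5}N^2,\qquad\frac1\tau\int_{-3\tau}^{3\tau}n(t)^2dt\le CN^2. \tag{22}$$

**Step 4: distant values of $t$ are almost orthogonal.**

By (22) there are $t\in[\tau_*,2\tau_*]$ and $s\in[-2\tau_*,-\tau_*]$ at which $\|\phi_\cdot-\bar\phi_1\|_*\le CR^{-1/10}N$ and $n\le CN$. Symmetry of $D_0$ gives

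$$\varepsilon(t-s)\langle\phi_t,V\phi_s\rangle=\langle(D_0+\varepsilon tV)\phi_t,\phi_s\rangle-\langle\phi_t,(D_0+\varepsilon sV)\phi_s\rangle .$$

Here $\varepsilon(t-s)\ge R^{-3/4}$. By (17) and (18), $|\langle\phi_t,V\phi_s\rangle|\le C\rho^8R^{-1/4}N^2$. Use $\|V\|\le C\rho$, (17) and (22) to move both arguments back to $[-3,3]$:

$$\int_{-3}^3|\langle\phi_t,V\phi_t\rangle|\,dt\le C\rho^9R^{-1/10}N^2 .$$

The argument for (19), applied to $\chi^{1/2}\phi_t$, gives

$$\|\chi^{1/2}\phi_t\|_*^2\le\langle\phi_t,V\phi_t\rangle+R^{-1/4}n(t)^2.$$

Also (22), (3) and (18) give $N^2\le C\rho\int_{-3}^3\|\phi_t\|^2dt+\mathrm{negl}$. Combining these with (17) and $R^{1/10}=\rho^{30}$, we obtain

$$\int_{-3}^3\|\chi^{1/2}\phi_t\|^2dt\le C\rho^{-12}\int_{-3}^3\|\phi_t\|^2dt+\mathrm{negl}.$$

On $[-3,3]$ the Gaussian density is comparable to $1$. So (i) and (ii) turn this into

$$\sum_y\langle1_{\mathcal G}1_{Q(y,R)}\rangle\le C\rho^{-12}\sum_y\langle\chi_y1_{\mathcal N}\rangle+\mathrm{negl}.$$

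Average over the translates of the lattice, multiply by $(4\ell/R)^3$, and use (15). ∎

## 6. Atypical regions and the end of the proof

**Proposition 11.** $\mathcal V\le C\rho\langle1_{\mathcal G}\rangle+C\lambda^{-15}$.

*Proof.* We construct a decomposition $B=X+Y$ for Lemma 7(b).

**Step 1: separating the edges of the band.** Put $s=\lambda^{-40}$ and let $g$ be the convolution kernel of $\zeta_s\mathsf C^{1/2}$. Realize $A=A^q+A^r$, where

$$A^q=\sum_{z\in(\mathbb Z/L\mathbb Z)^3}g(\cdot-z)q_z,\qquad A^r=(1-\zeta_s^2)^{1/2}Z .$$

Here the $q_z\in\mathbb R^3$ are standard Gaussians, $Z$ has law $\mu$, and all are independent. The covariance is correct because the band lies inside $(-\pi,\pi)^3$.

The fields in $[A^r]$ have variance at most $CRs$. So $\sup[A^r]\le\lambda^{-15}$ with probability at least $\frac12$. Lemma 6 in the variable $Z$ gives

$$A^r=A_0^r+a,\qquad[A_0^r]\le\lambda^{-15},\qquad\langle\|\omega a\|_2^2\rangle\le CM^2. \tag{23}$$

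Lemma 6 in the variable $q$, with weights $1$ and $\mathcal T=\{|q|_\infty\le\lambda/2\}$, gives

$$\Big\langle\sum_z|q_z|^21_{|q_z|\ge\lambda}\Big\rangle\le\mathsf PM^2. \tag{24}$$

Here $|q|_\infty=\max_z|q_z|$. In particular, the event $|q|_\infty>L^5$ has $\langle\cdot\rangle$-probability $O(1/L)$.

**Step 2: blocks.** Let $\ell'\asymp\lambda^{C'}$ be a power of two, with $C'$ a large constant. Let $\varphi_y$, $y\in\ell'\mathbb Z^3$, be a partition of unity with $\operatorname{supp}\varphi_y\subset Q(y,\ell')$ and $|\nabla\varphi_y|\le C/\ell'$. Put $q^y=(q_z)_{z\in Q(y,3\ell')}$ and

$$A^y=G_yq^y=\sum_{z\in Q(y,3\ell')}g(\cdot-z)q_z,\qquad B_y=\operatorname{curl}\sum_zg(\cdot-z)\varphi_y(z)q_z .$$

Then $\sum_yB_y=\operatorname{curl}A^q$. By (14), for large $C'$ we have

$$[A^q-A^y]\le O(L^{-\infty})|q|_\infty\quad\text{on }Q(y,\tfrac52\ell'), \tag{25}$$

$$\sum_{y:\,|q^y|_\infty\le2\lambda}|B_y-\varphi_y\operatorname{curl}A^y|\le\frac{C\lambda}{\ell'}\sum_z|\nabla g(x-z)||x-z|\le\lambda^{-15}. \tag{26}$$

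By Gaussian tails and (12), $A^q$ is $1$-good on $Q(y,2\ell')$ except with probability $\mathsf P\exp(-c\rho^2)$. By (25), $A^y$ is $2$-good there except with negligible Gaussian probability.

Since $[A^y]\le\mathsf P|q^y|_\infty$, we can choose a smooth partition of unity $1=\alpha_0+\alpha_1+\alpha_2$ in the variable $q^y$, the same for all $y$ and with gradients at most $\mathsf P$, such that:

- $\alpha_2=0$ for $|q^y|_\infty\le\lambda$, and $\alpha_2=1$ for $|q^y|_\infty\ge2\lambda$;
- $\alpha_1=0$ when $A^y$ is $2$-good on $Q(y,2\ell')$;
- $\alpha_0=0$ unless $A^y$ is $3$-good on $Q(y,2\ell')$.

Call $y$ *exceptional* if $[a]>\frac12$ somewhere in $Q(y,3\ell')$. By (1) there are at most $\mathsf P\|\omega a\|_2^2$ exceptional indices. Define

$$X=\operatorname{curl}a+\sum_y\alpha_2(q^y)B_y+\sum_{y\text{ exc.}}\alpha_0(q^y)B_y,$$

$$Y=\operatorname{curl}A_0^r+\sum_y\alpha_1(q^y)B_y+\sum_{y\text{ not exc.}}\alpha_0(q^y)B_y .$$

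Then $B=X+Y$ and $\|Y\|_\infty\le\mathsf P$. The map $q\mapsto\operatorname{curl}A^q$ is bounded from $\ell^2$ to $L^2$, so (23) and (24) give $\langle\|X\|_2^2\rangle\le\mathsf PM^2$. Taking conditional expectations given $A$ preserves these bounds and the value of $\langle\sigma\cdot Y\rangle$. By Lemma 7(b), it remains to bound $|\langle\sigma\cdot Y\rangle|$.

**Step 3: the first and last terms of $Y$.** The first term is at most $\lambda^{-15}$ pointwise.

Suppose that $y$ is not exceptional, $\alpha_0(q^y)\ne0$ and $|q|_\infty\le L^5$. By (23) and (25), $A$ is $4$-good on $Q(y,2\ell')$. So $\operatorname{supp}\varphi_y\subset\mathcal G$, and $|\operatorname{curl}A^y|\le2\rho$ there. By (26), the last term contributes at most $2\rho\langle1_{\mathcal G}\rangle+C\lambda^{-15}$.

**Step 4: the middle term.** Apply the lattice Fourier multiplier with symbol $\zeta_{s/2}(k)\,ik\times$ to the sequence $\varphi_y(z)q_z$, and restrict the result to $Q(y,3\ell')$. Call this vector $\xi^0(q^y)$. Since $\zeta_{s/2}\zeta_s=\zeta_s$, (14) gives

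$$B_y=G_y\xi^0(q^y)+O(L^{-\infty})|q^y|_\infty .$$

Split the indices $y$ into $8^3$ classes with disjoint blocks. Apply Lemma 8 to each class, with $\xi=\alpha_1\xi^0$, $h=1$ and $\theta_y=1$. The first term in that lemma, summed over the classes, is $\langle\sigma\cdot\sum_y\alpha_1B_y\rangle+O(L^{-\infty})$.

For the second term, put $m_y(x)=\sum_{z\in Q(y,3\ell')}|g(x-z)|$. The Cauchy–Schwarz inequality in $(q,q')$ bounds that term by

$$\big\|\,d(q)\,|q-q'|_\infty\big\|_{L^2(\gamma\otimes\gamma)}\sum_y\langle m_y\rangle .$$

The sum is at most $\mathsf P$. The function $d$ is bounded by $\mathsf P$ and vanishes outside a set of negligible Gaussian measure, so the first factor is negligible. Hence the middle term of $Y$ makes a negligible contribution. ∎

*Proof of Theorem 2(b).* Propositions 10 and 11 give $\mathcal V\le C\rho^{-3}\mathcal V+C\lambda^{-15}$. For large $L$ this implies $\mathcal V\le C\lambda^{-15}$, contradicting Proposition 9. So the standing assumption is false. This completes the proofs of Theorems 2 and 1. ∎
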